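\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times}

\numberwithin{equation}{section}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Calabi--Yau threefolds of Picard number one]{Abelian surfaces with complex multiplication and
simply connected Calabi--Yau threefolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simply connected projective Calabi--Yau threefold with Hodge numbers
$h^{1,1}=h^{2,1}=1$. More generally, for every $n$ with $1\leq n\leq 25$ we construct a simply
connected projective Calabi--Yau threefold with $h^{1,1}=1$ and $h^{2,1}=n$.
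\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a {\it Calabi--Yau threefold}, that is, a smooth complex projective threefold with trivial
canonical bundle and $H^1(X,\calO_X)=H^2(X,\calO_X)=0$. Its Hodge diamond is determined by the Picard number
$h^{1,1}$ and the number of moduli $h^{2,1}$. It is a basic problem to decide how small these two numbers can be.
Candelas, Constantin and Mishra \cite{CCM} listed the known examples with $h^{1,1}+h^{2,1}\leq 24$.
For Picard number one, only scattered values of $h^{2,1}$ have been found in this range. Some are due to
Tonoli \cite{To} and Kapustka \cite{Ka}, and the smallest ones come from quotients by free actions of finite groups.
The pair $(1,1)$ is the least possible for a threefold which is not rigid. Braun \cite{B} realized it
by threefolds whose fundamental groups have order 24. Lee obtained the same pair for a simply connected
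Moishezon threefold (see the survey \cite{L2}). We know of no simply connected projective example with Hodge
numbers $(1,1)$ in the literature, and of no example with Hodge numbers $(1,2)$, whatever the fundamental group.

The purpose of this note is to prove that all pairs $(1,n)$ with $1\leq n\leq 25$ occur for simply connected
Calabi--Yau threefolds (Theorem \ref{Main}). For $n=1$ and $n=2$ the ample generator of the Picard group has
degree 83 and 571 respectively (Corollary \ref{Cor}).

We use the smoothing of normal crossing varieties, which goes back to Friedman \cite{F} and
Kawamata and Namikawa \cite{KN}. Unions of two threefolds along a $K3$ surface were studied by Tyurin \cite{Ty},
and Lee \cite{L1} used them to produce examples of Picard number one. We glue along an abelian surface instead.
Unions of two $\bbP^2$-bundles over elliptic curves along an abelian surface appear in the work of Hulek and
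Ranestad \cite{HR}, and Zahariuc \cite{Z} considered reducible Calabi--Yau threefolds glued along the square of an
elliptic curve. What we add is a choice of the gluing data for which the smoothing is at once projective,
simply connected and of Picard number one.

The outline is as follows. Let $E$ be an elliptic curve with complex multiplication and let $A=E\times E$.
Each of the two projections $A\to E$ extends to a bundle $V_i\to E$ of del Pezzo surfaces of degree 9 or 5, which
contains $A$ as an anticanonical divisor and has $b_2(V_i)=2$. The normal bundle of $A$ in $V_i$ gives an isotropic
vector $N_i$ of the N\'eron--Severi lattice of $A$. We write $N_1+N_2$ as a sum $C_1+C_2$ of classes of smooth
curves, blow up $C_i$ in $V_i$, and glue the two threefolds along $A$. The union can be smoothed by a theorem of
Felten, Filip and Ruddat \cite{FFR}. The two components carry six divisor classes in all, while the
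N\'eron--Severi lattice of $A$ has rank 4. Hence there are two relations. One of them is $N_1+N_2=C_1+C_2$ and
disappears on the smoothing. The other gives an ample class, provided that its coefficients satisfy certain
inequalities. In this way the problem is reduced to finding four suitable vectors in a lattice of rank 4.

All varieties are defined over $\bbC$. The following notation is kept throughout:
\medskip

$R=\bbZ[\omega]$ : an order in an imaginary quadratic field, with $\im \omega>0$.
\medskip

$E=\bbC/R$, $A=E\times E$ : the coordinates on $A$ are $(x,y)$.
\medskip

$q_1, q_2$ : the projections $A\to E$ given by $q_1(x,y)=y$ and $q_2(x,y)=x$.
\medskip

$e(\ )$ : the topological Euler number.

\section{Lattices and del Pezzo bundles}

\subsection{Preliminaries}\label{Smoothing}
Let $X_0=Y_1\cup Y_2$ be a projective variety with normal crossings, whose two components are smooth and meet
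along a smooth connected divisor $D$. It is called {\it $d$-semistable} if
$N_{D/Y_1}\otimes N_{D/Y_2}\cong\calO_D$. We need the following special case of \cite{FFR}, Theorem 1.1
(see also Chan, Leung and Ma \cite{CLM}).
\medskip

{\it If $X_0$ is $d$-semistable and its dualizing sheaf is trivial, then there is a proper flat map
$\calX\to\Delta$ from a complex manifold to a disc, whose central fibre is $X_0$ and whose other fibres are smooth.}
\medskip

\noindent
The total space is smooth because the smoothing is attached to a nowhere vanishing section of
$N_{D/Y_1}\otimes N_{D/Y_2}$ (\cite{FFR}, \S 1). In contrast with \cite{KN}, the vanishing of $H^1(Y_i,\calO_{Y_i})$
is not assumed. It will fail in our case.

We also use two standard facts on such a family, when it is projective (Clemens \cite{C}). Let $X$ be a smooth fibre.
First, $\calX$ retracts onto $X_0$, and $X$ is obtained from the complements of open tubular neighborhoods of $D$
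in $Y_1$ and $Y_2$ by identifying their boundaries as circle bundles over $D$. Second, the monodromy on
$H^k(X,\bbQ)$ is unipotent, and its invariant part is the image of $H^k(\calX,\bbQ)=H^k(X_0,\bbQ)$.

\subsection{The N\'eron--Severi lattice of $E\times E$}\label{NS}
By the Appell--Humbert theorem, the lattice $\NS(A)$ consists of the hermitian forms
$$\bigl(a|x|^2+b|y|^2+2\re(cx\bar y)\bigr)/\im\omega \qquad (a,b\in\bbZ,\ c\in R).$$
We write $(a,b;c)$ for this form. The intersection pairing is
$$(a,b;c)\cdot(a',b';c')=ab'+a'b-2\re(c\bar c').$$
The fibres of $q_1$ and $q_2$ have the classes $F_1=(0,1;0)$ and $F_2=(1,0;0)$. For $C=(a,b;c)$ we put
$$\delta=\delta(C)=ab-|c|^2=C^2/2,\qquad \mu=\mu(C)=\min(a,b).$$
We call $C$ {\it good} if it is primitive, $a,b>0$, and either $\delta=0$, or $\delta>0$, $\mu\geq 2$ and
\begin{equation}\label{star}
|z|^2\neq j(\mu-j\delta)\quad\text{for all integers $1\leq j<\mu$ and all } z\in jc+\mu R.
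\end{equation}
Note that (\ref{star}) is automatic if $\delta>\mu$. If $\delta=\mu$ it means $c\notin\mu R$. If $\delta=\mu-1$
it means that $c$ is not congruent to a unit of $R$ modulo $\mu R$.

\subsection{Lemma}\label{Curve}
{\it A good class $C$ is the class of a smooth irreducible curve of genus $\delta(C)+1$.}

\begin{proof}
If $\delta=0$, the form is semi-positive of rank one, so $C$ is a positive multiple of the class of an elliptic
curve. The multiple is 1 since $C$ is primitive.

If $\delta>0$, then $C$ is a polarization of type $(1,\delta)$. It is represented by a smooth irreducible curve
unless there is an elliptic curve $\Gamma$ with $C\cdot\Gamma=1$ (\cite{BL}, \S 10.1 and Corollary 11.8.2).
Suppose that $\Gamma=(a',b';c')$ is such a curve, so that $a'b'=|c'|^2$. By symmetry we may assume $\mu=a$.
If $a'=0$, then $c'=0$ and $C\cdot\Gamma=ab'\neq 1$. Hence $j=a'$ is positive. For $z=jc-ac'$ we have
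$$|z|^2=ja\,(C\cdot\Gamma)-j^2\delta=j(\mu-j\delta).$$
By (\ref{star}) this forces $j\geq\mu$, and hence $j=\mu$, $\delta=1$ and $z=0$. Then $c'=c$ and
$ab'=|c|^2=ab-1$, which is impossible for $a\geq 2$.
\end{proof}

\subsection{Lemma}\label{dP}
{\it Let $T$ be a subgroup of $E$. Assume that either $d=9$ and $3T=0$, or $d=5$ and $T$ has order $5$.
Then there is a del Pezzo surface $Z$ of degree $d$ containing $E$ as an anticanonical curve, such that the action of
$T$ on $E$ by translations extends to $Z$ and $H^2(Z,\bbQ)^T=\bbQ K_Z$.}

\begin{proof}
Embed $E$ in $\bbP^2$ by three times the origin. For $d=9$ we take $Z=\bbP^2$.

For $d=5$, let $Q$ generate $T$ and let $Z$ be the blow-up of the points $p_i=(5-i)Q$, $1\leq i\leq 4$.
The sums of three of them are $6Q,7Q,8Q,9Q\neq 0$. Thus no three are collinear and $Z$ is a del Pezzo surface.
Let $l,e_1,\dots,e_4$ be the usual basis of $\Pic(Z)$ and let $r:\Pic(Z)\to\Pic(E)$ be the restriction.
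The lattice $K_Z^{\perp}$ is of type $A_4$, with simple roots
$$\alpha_1=e_1-e_2,\quad \alpha_2=e_2-e_3,\quad \alpha_3=e_3-e_4,\quad \alpha_4=l-e_1-e_2-e_3.$$
Put $\alpha_0=-(\alpha_1+\dots+\alpha_4)$. Identifying $\Pic^0(E)$ with $E$, we find $r(\alpha_i)=Q$ for all
$0\leq i\leq 4$. The product $w=s_1s_2s_3s_4$ of the simple reflections permutes the $\alpha_i$ cyclically and
sends $e_4$ to $e_1$. Since $K_Z^{\perp}$ and $e_4$ generate $\Pic(Z)$, it follows that $r\circ w=\tau_*\circ r$,
where $\tau$ is the translation by $p_1-p_4=3Q$.

Now contract the four curves $w(e_i)$. This gives a morphism $Z\to\bbP^2$ which embeds $E$ by the class
$\tau_*r(l)$ and sends $w(e_i)$ to $\tau(p_i)$. Hence $\tau$ extends to an automorphism $g$ of $Z$ with $g_*=w$.
As $g^5$ acts trivially on $\Pic(Z)$, it is the identity. Finally $3Q$ generates $T$, and $w$ fixes no non-zero
vector of $K_Z^{\perp}$.
\end{proof}

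\subsection{Del Pezzo bundles containing $A$}\label{Bundle}
We say that a pair $(d,c)$, with $c\in R$, is {\it allowed} if $d=9$ and $c\in 3R$, or if $d=5$, $c\notin 5R$
and 5 divides $|c|^2$. For such a pair put $\lambda=\bar c/d$ and
$$N=(d,|c|^2/d;c).$$
This is the form $d|x+\lambda y|^2/\im\omega$. The group $T=(\lambda R+R)/R$ satisfies the hypothesis of
Lemma \ref{dP}. Indeed, for $d=5$ the multiplication by $\bar c$ on $R/5R$ is non-zero and has determinant zero.
Let $Z$ be the resulting surface and define
$$V=(Z\times\bbC)/R,$$
where $m\in R$ acts on $Z$ through $\lambda m\in T$ and on $\bbC$ by $y\mapsto y+m$. The map
$(x,y)\mapsto(x+\lambda y,y)$ identifies $A$ with the divisor $(E\times\bbC)/R$ of $V$, and $q_1$ extends to a
fibre bundle $V\to E$ with fibre $Z$. We denote by $F$ the class of a fibre. The threefold $V$ is the quotient of
$Z\times(\bbC/dR)$ by a free action of the finite group $R/dR$. Hence it is smooth and projective, and the following hold.
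\medskip

(V1) $A$ is an anticanonical divisor of $V$, and its normal bundle has the class $N$.
\smallskip

(V2) $A$ and $F$ form a basis of $H^2(V,\bbQ)$, and $\alpha A+\beta F$ is ample for $\alpha,\beta>0$.
\smallskip

(V3) $V\to E$ induces isomorphisms on $\pi_1$ and on the cohomology of the structure sheaves, and $e(V)=0$.
\medskip

\noindent
For (V1), let $\eta$ be a non-zero 2-form on $Z$ with a simple pole along $E$. It is $T$-invariant because its
residue is, so $\eta\wedge dy$ descends to $V$. On $E\times(\bbC/dR)$ the normal bundle is the pull-back of a line
bundle of degree $d$ on the first factor, whose coordinate is $x+\lambda y$. The assertion (V2) is checked on the
covering $Z\times(\bbC/dR)$, and (V3) holds because $Z$ is a rational surface.

Exchanging $x$ and $y$, and taking $\lambda=c/d$, we obtain in the same way a bundle which extends $q_2$. For this
one the normal bundle of $A$ has the class $(|c|^2/d,d;c)$.

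\subsection{Admissible quadruples}\label{Adm}
Consider four vectors of $\NS(A)$ of the form
$$N_1=(d_1,|t|^2/d_1;t),\quad N_2=(|s|^2/d_2,d_2;s),\quad C_i=(a_i,b_i;c_i)\quad(i=1,2).$$
We call $(N_1,N_2,C_1,C_2)$ {\it admissible} if it satisfies the conditions below.
\medskip

(A1) The pairs $(d_1,t)$ and $(d_2,s)$ are allowed, and $N_1+N_2=C_1+C_2$.
\smallskip

(A2) $c_1$ and $c_2$ are linearly independent over $\bbR$, and the rational numbers $\theta_1,\theta_2$ defined by
$t=\theta_1c_1+\theta_2c_2$ satisfy $0<\theta_2<\theta_1<1$.
\smallskip

(A3) The following two numbers are positive:
$$\beta_1=d_2-(1-\theta_1)b_1-(1-\theta_2)b_2,\qquad \beta_2=d_1-\theta_1a_1-\theta_2a_2.$$

(A4) $C_1$ and $C_2$ are good.
\medskip

\noindent
A comparison of the three entries then gives the relation
\begin{equation}\label{rel}
N_1-\theta_1C_1-\theta_2C_2=\beta_2F_2-\beta_1F_1 .
\end{equation}
Table 1 contains the seven choices of $\omega$, $N_1$, $N_2$, $c_1$, $c_2$ which we shall use.

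\begin{table}[h]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{rlllll}
 & \omega & N_1 & N_2 & c_1 & c_2\\
1) & \sqrt{-2} & (9,6;6+3\omega) & (1,9;3) & 7+4\omega & 2-\omega\\
2) & (1+\sqrt{-11})/2 & (5,1;1+\omega) & (3,5;1+2\omega) & 2+\omega & 2\omega\\
3) & (1+\sqrt{-11})/2 & (5,1;1+\omega) & (3,5;1+2\omega) & 1 & 1+3\omega\\
4) & \sqrt{-3} & (9,4;3+3\omega) & (3,9;3\omega) & 4+3\omega & -1+3\omega\\
5) & (1+\sqrt{-3})/2 & (9,1;3\omega) & (1,9;3) & -1+4\omega & 4-\omega\\
6) & \sqrt{-1} & (9,2;3+3\omega) & (1,9;3) & 3+4\omega & 3-\omega\\
7) & \sqrt{-1} & (9,1;3) & (1,5;2+\omega) & 2-\omega & 3+2\omega
\end{array}
\]
\caption{}
\end{table}

\subsection{Remark}
By (A2) the classes $F_1,F_2,C_1,C_2$ are linearly independent. This is where complex multiplication is needed,
since otherwise $\NS(E\times E)$ has rank 3.

\section{Calabi--Yau threefolds of Picard number one}

Our main result is the following.

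\subsection{Theorem}\label{Main}
{\it For every integer $n$ with $1\leq n\leq 25$ there exists a simply connected projective Calabi--Yau threefold
$X$ with $h^{1,1}(X)=1$ and $h^{2,1}(X)=n$.}

\medskip

We begin with the part of the proof which concerns only the lattice.

\subsection{Lemma}\label{Key}
{\it For every $n$ with $1\leq n\leq 25$ there exist an order $R$ and an admissible quadruple with
$\delta(C_1)+\delta(C_2)=n-1$.}

\begin{proof}
Table 2 assigns to each $n$ one of the cases of Table 1 and the integers $a_i,b_i$. It also records
$\delta_i=\delta(C_i)$ and $\beta_i$, which are computed from the values of $|c_i|^2$ and $\theta_i$ given below.
The conditions (A1), (A2) and (A3) can be read off from these data.

It remains to check (A4). Each $c_i$ is a primitive vector of $R$, except for $c_2$ in Case 2, where $a_2$ is odd.
Hence all $C_i$ are primitive. Moreover $\mu(C_i)\geq 2$ whenever $\delta_i>0$. Thus we only have to verify
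(\ref{star}) for the classes with $0<\delta\leq\mu$. In Cases 1 to 4 the units of $R$ are $\pm1$.
\smallskip

{\it Case} 1: $n=1,10,11$.

Here $(|c_1|^2,|c_2|^2)=(81,6)$ and $(\theta_1,\theta_2)=(4/5,1/5)$. For $n=1$ both classes are isotropic.
Only $n=10$ needs attention. The class $C_1$ has $(\mu,\delta)=(8,7)$, and $7+4\omega\not\equiv\pm1$ modulo $8R$.
The class $C_2$ has $\mu=\delta=2$, and $c_2\notin 2R$.
\smallskip

{\it Case} 2: $n=2,4$.

Here $(|c_1|^2,|c_2|^2)=(9,12)$ and $(\theta_1,\theta_2)=(1/2,1/4)$. For $n=2$ the class $C_1$ has
$(\mu,\delta)=(2,1)$, and $2+\omega\not\equiv\pm1$ modulo $2R$. For $n=4$ the class $C_2$ has $\mu=\delta=3$,
and $2\omega\notin 3R$.
\smallskip

{\it Case} 3: $n=5$.

Here $(|c_1|^2,|c_2|^2)=(1,31)$ and $(\theta_1,\theta_2)=(2/3,1/3)$. The class $C_2$ has $(\mu,\delta)=(5,4)$,
and $1+3\omega\not\equiv\pm1$ modulo $5R$.
\smallskip

{\it Case} 4: $n=3,6,8,9$.

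Here $(|c_1|^2,|c_2|^2)=(43,28)$ and $(\theta_1,\theta_2)=(4/5,1/5)$. For $n=6,8,9$ the class $C_1$ has
$(\mu,\delta)=(6,5)$ or $(7,6)$, and $4+3\omega$ is not congruent to $\pm1$ modulo $6R$ or $7R$.
The class $C_1$ for $n=3$ and the class $C_2$ for $n=8,9$ have $(\mu,\delta)=(5,2)$ and $c\equiv 4+3\omega$
modulo $5R$. For $j=1$ the equation $|z|^2=3$ gives $z=\pm\omega\not\equiv c$. For $j=2$ the equation $|z|^2=2$
has no solution in $R$. For $j\geq 3$ the right-hand side of (\ref{star}) is negative.
\smallskip

{\it Case} 5: $n=7,17,25$.

Here $(|c_1|^2,|c_2|^2)=(13,13)$ and $(\theta_1,\theta_2)=(4/5,1/5)$. All classes satisfy $\delta>\mu$.
\smallskip

{\it Case} 6: $n=12,14,16$ and $18\leq n\leq 24$.

Here $(|c_1|^2,|c_2|^2)=(25,10)$ and $(\theta_1,\theta_2)=(4/5,1/5)$. All classes satisfy $\delta\geq\mu$,
which suffices because $c_1$ and $c_2$ are primitive.
\smallskip

{\it Case} 7: $n=13,15$.

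Here $(|c_1|^2,|c_2|^2)=(5,13)$ and $(\theta_1,\theta_2)=(6/7,3/7)$. All classes satisfy $\delta=0$ or $\delta>\mu$.
\end{proof}

\begin{table}[ht]
\[
\begin{array}{rccccll}
n & {\rm Case} & (a_1,b_1) & (a_2,b_2) & (\delta_1,\delta_2) & \beta_1 & \beta_2\\
\noalign{\smallskip}
1 & 1 & (9,9) & (1,6) & (0,0) & 12/5 & 8/5\\
2 & 2 & (5,2) & (3,4) & (1,0) & 1 & 7/4\\
3 & 4 & (5,9) & (7,4) & (2,0) & 4 & 18/5\\
4 & 2 & (3,3) & (5,3) & (0,3) & 5/4 & 9/4\\
5 & 3 & (1,1) & (7,5) & (0,4) & 4/3 & 2\\
6 & 4 & (8,6) & (4,7) & (5,0) & 11/5 & 9/5\\
7 & 5 & (8,2) & (2,8) & (3,3) & 11/5 & 11/5\\
8 & 4 & (6,8) & (6,5) & (5,2) & 17/5 & 3\\
9 & 4 & (7,7) & (5,6) & (6,2) & 14/5 & 12/5\\
10 & 1 & (8,11) & (2,4) & (7,2) & 18/5 & 11/5\\
11 & 1 & (7,13) & (3,2) & (10,0) & 24/5 & 14/5\\
12 & 6 & (8,4) & (2,7) & (7,4) & 13/5 & 11/5\\
13 & 7 & (5,1) & (5,5) & (0,12) & 2 & 18/7\\
14 & 6 & (4,9) & (6,2) & (11,2) & 28/5 & 23/5\\
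15 & 7 & (4,2) & (6,4) & (3,11) & 17/7 & 3\\
16 & 6 & (4,8) & (6,3) & (7,8) & 5 & 23/5\\
17 & 5 & (7,3) & (3,7) & (8,8) & 14/5 & 14/5\\
18 & 6 & (8,5) & (2,6) & (15,2) & 16/5 & 11/5\\
19 & 6 & (7,5) & (3,6) & (10,8) & 16/5 & 14/5\\
20 & 6 & (6,5) & (4,6) & (5,14) & 16/5 & 17/5\\
21 & 6 & (5,7) & (5,4) & (10,10) & 22/5 & 4\\
22 & 6 & (6,6) & (4,5) & (11,10) & 19/5 & 17/5\\
23 & 6 & (7,6) & (3,5) & (17,5) & 19/5 & 14/5\\
24 & 6 & (6,7) & (4,4) & (17,6) & 22/5 & 17/5\\
25 & 5 & (5,5) & (5,5) & (12,12) & 4 & 4
\end{array}
\]
\caption{}
\end{table}

\begin{proof}[Proof of Theorem \ref{Main}]
Take an admissible quadruple as in Lemma \ref{Key}. For $i=1,2$ let $V_i\supset A$ be the del Pezzo bundle of
\ref{Bundle} which extends $q_i$ and in which the normal bundle of $A$ has the class $N_i$.
\smallskip

{\it Step} 1: The normal crossing variety.

By Lemma \ref{Curve} we can represent $C_1$ and $C_2$ by smooth irreducible curves, denoted by the same letters.
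Their classes are nef and not proportional, so $C_1+C_2$ is ample. Every line bundle algebraically equivalent
to an ample line bundle on $A$ is a translate of it. Hence by (A1), after translating both curves, we have
\begin{equation}\label{dss}
\calO_A(C_1+C_2)\cong N_{A/V_1}\otimes N_{A/V_2}.
\end{equation}
Let $\sigma_i:Y_i\to V_i$ be the blow-up along $C_i$, with exceptional divisor $G_i$. The strict transform
$A_i=\sigma_i^*A-G_i$ is isomorphic to $A$. It is an anticanonical divisor of $Y_i$, with normal bundle
$N_{A/V_i}(-C_i)$. Let $X_0$ be the union of $Y_1$ and $Y_2$, glued transversally along $A_1=A=A_2$.
It is $d$-semistable by (\ref{dss}). Its dualizing sheaf is trivial on both components, and hence trivial,
because $A$ is compact and connected.

By (V3) we have $H^2(Y_i,\calO_{Y_i})=0$, and the restriction
$$H^1(Y_1,\calO_{Y_1})\oplus H^1(Y_2,\calO_{Y_2})\to H^1(A,\calO_A)$$
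is the K\"unneth isomorphism of $E\times E$. The exact sequence
$0\to\calO_{X_0}\to\calO_{Y_1}\oplus\calO_{Y_2}\to\calO_A\to 0$ now gives
\begin{equation}\label{van}
H^1(X_0,\calO_{X_0})=H^2(X_0,\calO_{X_0})=0.
\end{equation}

{\it Step} 2: Projectivity.

Choose a rational number $\theta$ with $\theta_2<\theta<\theta_1$ and define $\bbQ$-divisor classes on $Y_1$ and $Y_2$ by
\begin{equation}\label{L}
\begin{aligned}
L_1&=\sigma_1^*\bigl((1-\theta_1)A+\beta_1F\bigr)+(\theta_1-\theta)A_1,\\
L_2&=\sigma_2^*\bigl(\theta_2A+\beta_2F\bigr)+(\theta-\theta_2)A_2.
\end{aligned}
\end{equation}
Their restrictions to $A$ are
$$\beta_1F_1+(1-\theta)N_1-(\theta_1-\theta)C_1\quad\text{and}\quad \beta_2F_2+\theta N_2-(\theta-\theta_2)C_2 .$$
These two classes coincide by (A1) and (\ref{rel}). Call the common class $h$. Adding $\theta$ times the first
expression to $1-\theta$ times the second, we get
$$h=\theta\beta_1F_1+(1-\theta)\beta_2F_2+\theta(1-\theta_1)C_1+(1-\theta)\theta_2C_2 .$$
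All coefficients are positive, so $h$ is ample.

Every real divisor class on $Y_i$ can be written uniquely as $\sigma_i^*M+\varepsilon A_i$. Consider those for which
$M$ is ample, $\varepsilon>0$, and the restriction to $A_i$ is ample. They form an open set. Each of them is nef:
it is positive on the curves in $A_i$, and both summands are non-negative on any other curve. By Kleiman's theorem
they are all ample. This applies to $L_i$ by (V2), (A2) and (A3).

A common multiple of $L_1$ and $L_2$ is given by line bundles whose restrictions to $A$ differ by an element of
$\Pic^0(A)=q_1^*\Pic^0(E)\oplus q_2^*\Pic^0(E)$. Since $q_i$ extends to $Y_i$, we can remove this difference by twisting
with numerically trivial line bundles. The two line bundles then glue to an ample line bundle on $X_0$.
\smallskip

{\it Step} 3: The smoothing.

Let $\calX\to\Delta$ be a smoothing of $X_0$ as in \ref{Smoothing}. We shrink $\Delta$ when necessary, and denote by
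$X$ a smooth fibre. By (\ref{van}) and semicontinuity, the groups $H^1$ and $H^2$ of the structure sheaf vanish for $X$
and for $\calX$. The exponential sequence gives
\begin{equation}\label{pic}
\Pic(\calX)\cong H^2(\calX,\bbZ)\cong H^2(X_0,\bbZ)\cong\Pic(X_0).
\end{equation}
Hence $K_{\calX}$ is trivial, and the ample line bundle of Step 2 extends to a relatively ample one.
Thus the family is projective and $X$ is a Calabi--Yau threefold.
\smallskip

{\it Step} 4: The fundamental group.

The kernel of the surjection $\pi_1(Y_i\setminus A_i)\to\pi_1(Y_i)$ is normally generated by a small loop around $A_i$.
A fibre of $G_i\to C_i$ is a projective line meeting $A_i$ transversally at one point, so this loop is trivial.
By \ref{Smoothing} and van Kampen's theorem, $\pi_1(X)$ is therefore the push-out of
$\pi_1(Y_1)\leftarrow\pi_1(A)\to\pi_1(Y_2)$. By (V3) these maps are the two projections of $\pi_1(A)=R\oplus R$
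onto $R$. The push-out is trivial, and $X$ is simply connected.
\smallskip

{\it Step} 5: The Hodge numbers.

The map $H^1(Y_1,\bbQ)\oplus H^1(Y_2,\bbQ)\to H^1(A,\bbQ)$ is bijective. By the Mayer--Vietoris sequence,
$H^2(X_0,\bbQ)$ is the kernel of
$$H^2(Y_1,\bbQ)\oplus H^2(Y_2,\bbQ)\to H^2(A,\bbQ).$$
The source has dimension 6 by (V2), and the image contains the independent classes $F_1,F_2,C_1,C_2$.
Hence $b_2(X_0)\leq 2$.

Since $h^{2,0}(X)=0$, the monodromy on $H^2(X,\bbZ)$ fixes the polarization and preserves a definite form on the
primitive part. It is thus of finite order, and being unipotent it is trivial. By \ref{Smoothing} the map
$H^2(X_0,\bbQ)\to H^2(X,\bbQ)$ is surjective. The class of $\calO_{\calX}(Y_2)$ lies in its kernel, and it is non-zero
because it restricts to $A_1$ on $Y_1$. Therefore $b_2(X)\leq 1$, that is, $h^{1,1}(X)=1$.

Finally $e(A)=e(V_i)=0$, so
$$e(X)=e(Y_1)+e(Y_2)=e(C_1)+e(C_2)=-2\delta(C_1)-2\delta(C_2)=2-2n.$$
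As $e(X)=2h^{1,1}(X)-2h^{2,1}(X)$, we conclude that $h^{2,1}(X)=n$.
\end{proof}

\subsection{Corollary}\label{Cor}
{\it There exist simply connected Calabi--Yau threefolds of Picard number one for which $h^{2,1}$ and the
invariants of the ample generator $H$ are}
$$(h^{2,1},\ H^3,\ c_2\cdot H)=(1,83,74)\quad\text{\it and}\quad(2,571,130).$$

\begin{proof}
Let $X$ be the threefold constructed above for $n=1$ or $n=2$. In (\ref{L}) put $\theta=\theta_2$ and divide by
$\theta_1-\theta_2$. We obtain classes $\sigma_1^*M_1-G_1$ and $\sigma_2^*M_2$ with the same restriction to $A$, where
$$
\begin{array}{lll}
n=1: & M_1=\tfrac43A+4F, & M_2=\tfrac13A+\tfrac83F;\\
\noalign{\smallskip}
n=2: & M_1=3A+4F, & M_2=A+7F.
\end{array}
$$
The restrictions of $M_1,M_2$ to $A$ are $(12,12;8+4\omega)$, $(3,3;1)$ for $n=1$, and $(15,7;3+3\omega)$,
$(10,5;1+2\omega)$ for $n=2$.

The $M_i$ are classes of line bundles. This is clear for $n=2$. For $n=1$, the $\bbP^2$-bundle $V_i$ over a curve has
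a line bundle of degree one on the fibres. Hence $M_i$ differs from an integral class by a rational multiple of $F$.
This multiple is an integer, because $M_i|_A$ is integral and $F_i$ is primitive. As in Step 2 we get a line bundle
on $X_0$, and by (\ref{pic}) a line bundle $H$ on $X$. By flatness,
\begin{align*}
H^3&=M_1^3-3M_1\cdot C_1+(N_1+C_1)\cdot C_1+M_2^3,\\
\chi(X,H)&=\chi(V_1,M_1)-\chi(C_1,M_1)+\chi(V_2,M_2)-\chi(A,M_2).
\end{align*}
For $M=\alpha A+\beta F$ on a bundle $V$ as in \ref{Bundle}, the covering $Z\times(\bbC/dR)$ shows that
$M^3=3\alpha^2\beta d$ and $\chi(V,M)=\beta\,\chi(Z,-\alpha K_Z)$. This gives
$$
\begin{array}{lll}
n=1: & H^3=192-120+3+8=83, & \chi=60-40+8-8=20;\\
\noalign{\smallskip}
n=2: & H^3=540-78+4+105=571, & \chi=124-25+42-35=106.
\end{array}
$$
We have $\Pic(X)\cong\bbZ$ since $X$ is simply connected. As $83$ and $571$ are prime, $H$ is the ample generator.
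The value of $c_2\cdot H$ follows from $\chi(X,H)=H^3/6+c_2\cdot H/12$.
\end{proof}

Our proof gives no equations for these threefolds, and we would like to know a projective model of one of them.

\subsection{Problem}
The bound 25 in Theorem \ref{Main} only marks the end of Table 2. What is the least positive integer which is not
the number of moduli of a simply connected Calabi--Yau threefold of Picard number one?

The threefold with $n=1$ moves in a one-parameter family, and a mirror partner would again have Hodge numbers
$(1,1)$. Does this family have a point of maximally unipotent monodromy? And is there a one-parameter family whose
Picard--Fuchs equation yields the invariants $H^3=83$ and $c_2\cdot H=74$?

\end{document}
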